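# The Shelah Weak Hypothesis can fail at $\aleph_{\omega_1\cdot\omega_1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Shelah Weak Hypothesis (SWH) says that for every $\lambda$ only countably many singular $\mu<\lambda$ satisfy $\mathrm{pp}(\mu)\ge\lambda$. Gitik showed that it can fail at former large cardinals. We show, from a supercompact cardinal, that it can fail at $\aleph_{\omega_1\cdot\omega_1}$. A failure at any smaller cardinal would refute the pcf conjecture for intervals. The version of SWH for uncountable cofinality fails in the same model at the least conceivable place, $\aleph_{\omega_1\cdot\omega}$. In a second model the version for countable cofinality fails below $\aleph_{\omega_2}$. The proof uses no Prikry-type forcing.

## 1. Introduction

Let $\mu$ be singular. A cardinal is *represented at* $\mu$ if it equals $\mathrm{cf}(\prod A/U)$, where $A$ is a cofinal set of $\mathrm{cf}(\mu)$ regular cardinals below $\mu$ and $U$ is an ultrafilter containing the cobounded subsets of $A$. The supremum of the represented cardinals is $\mathrm{pp}(\mu)$.

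Shelah [S2, §1] conjectured that each of the following strong negations of SWH is consistent.

- **(A)** For some $\lambda$, uncountably many $\mu<\lambda$ of cofinality $\omega$ have $\mathrm{pp}(\mu)>\lambda$.
- **(B)** For some $\lambda$, infinitely many $\mu<\lambda$ of uncountable cofinality have $\mathrm{pp}(\mu)>\lambda$, witnessed by countably complete ideals.

A main motivation is the problem whether $\mathrm{pp}(\aleph_\omega)<\aleph_{\omega_1}$, since a counterexample would violate SWH among the small alephs. The paper of Gitik and Shelah [GS] arose from an attempt to force the negation of SWH. It proves that certain natural configurations are impossible.

**Previous results.** Gitik later proved that SWH can fail. His short extenders forcings [G1] also give a countable set of regular cardinals with uncountable pcf. His forcings with overlapping extenders [G2] give strong failures of SWH for various cofinalities, and Eisworth [E] used them to separate different pseudopowers. In these models the singular cardinals involved are former large cardinals or limits of them.

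Jirattikansakul [J] combined overlapping extenders with collapses to violate the singular cardinal hypothesis at $\aleph_{\omega_1}$, but that result does not give a failure of SWH. To my knowledge, no failure of SWH was known below the first fixed point of the aleph function.

**New results.** Products in subscripts are ordinal products. In both theorems, $\theta$ is an infinite successor cardinal below a supercompact cardinal. A 1-extendible cardinal above $\theta$ suffices.

**Theorem 1.1.** *There is a model of ZFC with the same subsets of $\theta$ in which the following hold, where $\lambda=\aleph_{\theta\cdot\theta+1}$.*

1. *$\aleph_\theta$ is a strong limit cardinal and $2^{\aleph_\theta}=\lambda$.*
2. *For every $\beta<\theta$, $\mathrm{pp}(\aleph_{\theta\cdot(\beta+1)})=\lambda$. This is witnessed by an increasing $\theta$-sequence of regular cardinals whose product has true cofinality $\lambda$ modulo the bounded ideal.*
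3. *For every limit $\gamma<\theta$, $\mathrm{pp}(\aleph_{\theta\cdot\gamma})=\aleph_{\theta\cdot(\gamma+1)}$.*

**Theorem 1.2.** *There is a model of ZFC with the same subsets of $\theta$ in which, for some $\delta<\theta^+$, there are $\theta$ many $\mu<\aleph_\delta$ of cofinality $\omega$ with $\mathrm{pp}(\mu)>\aleph_\delta$.*

Take $\theta=\omega_1$. Theorem 1.2 gives (A) below $\aleph_{\omega_2}$. Theorem 1.1 gives (B) at $\aleph_{\omega_1\cdot\omega}$, which is the first cardinal with infinitely many singular cardinals of uncountable cofinality below it. It also makes SWH fail at $\aleph_{\omega_1\cdot\omega_1}$. This location is optimal in the following sense.

**Proposition 1.3 (ZFC).** *If SWH fails at some $\lambda<\aleph_{\omega_1\cdot\omega_1}$, then some countable interval of regular cardinals has uncountable pcf.*

We use two facts of pcf theory [S1, AM].

- **(P1)** The cardinals represented at $\mu$ form an interval of regular cardinals beginning at $\mu^+$.
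- **(P2)** Suppose $|A|<\min A$ and every ultrafilter on $A$ containing the cobounded sets gives cofinality at least $\lambda$. Then $\prod A$ is $\lambda$-directed modulo the bounded ideal.

*Proof of Proposition 1.3.* For some $\beta$, uncountably many witnesses lie strictly between $\aleph_{\omega_1\cdot\beta}$ and $\aleph_{\omega_1\cdot(\beta+1)}$. Hence $\lambda\ge\aleph_{\omega_1\cdot(\beta+1)}$, and any such witness $\mu$ has $\mathrm{pp}(\mu)\ge\mu^{+\omega_1}$. The regular cardinals between $\aleph_{\omega_1\cdot\beta}$ and $\mu$ form a countable interval. Its pcf is uncountable by (P1). ∎

Whether such an interval can exist is open, and this paper does not decide it. I do not claim that the location in Theorem 1.2 is optimal. The large cardinal assumption is stronger than Gitik's.

**Method.** We iterate ultrapowers at $\theta$ many superstrong cardinals, returning to each one cofinally often. To the final iterate we adjoin $\theta$-sequences and collapsing maps, obtaining a model $W$. The main point is that, for each step $s$, the model $W$ lies inside a mild generic extension $O_s$ of the *single* ultrapower of $V$ by the $s$-th extender. Ordinals with different cofinalities in some $O_s$ have different cofinalities in $W$. This replaces the Prikry property.

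Several ingredients are borrowed.

- The use of overlapping extenders against SWH is due to Gitik [G2].
- Studying a model through the iterates that contain it goes back to Bukovský and Dehornoy [B, D].
- Extender-based generics are obtained from iterated ultrapowers and Cohen generics in [M, BHU, H].
- Lemma 3.2 is a form of Kunen's commuting ultrapowers argument.
- Lemma 4.2 uses Woodin's method of altering a generic; see [C].

## 2. Narrow embeddings

Cardinalities and closure properties are computed in $V$ unless stated otherwise. "Definable" allows parameters. A forcing is *$\nu^+$-closed* if descending sequences of length at most $\nu$ have lower bounds. All nontrivial embeddings below have critical point above $\theta^+$.

An elementary embedding $k:N\to N'$ of inner models is *$\nu$-narrow* if every element of $N'$ has the form $k(\varphi)(b)$, where $\varphi\in N$ is a function on $\nu$ and $b<k(\nu)$.

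Such a $k$ is the ultrapower by its *extender* $k\restriction P(\nu)^N$. It is therefore determined by its extender, and it is definable in $N$ if the extender belongs to $N$. It is $\nu'$-narrow for every $\nu'\ge\nu$, and it is continuous at ordinals of $N$-cofinality greater than $\nu$.

For any elementary $k$, let $k^{[\nu]}$ be the $\nu$-narrow embedding with extender $k\restriction P(\nu)^N$. It is obtained by collapsing the hull of the elements $k(\varphi)(b)$.

We use three standard facts.

**(N1)** If $k$ is $\nu$-narrow and $k'$ is $k(\nu)$-narrow, then $k'\circ k$ is $\nu$-narrow.

**(N2)** Let $L$ be $\nu$-narrow on $V$, and let $N\supseteq P(\nu)$ be a definable inner model. Suppose every function $\nu\to N$ is a union of at most $\theta$ elements of $N$. Then $L\restriction N:N\to L(N)$ is $\nu$-narrow. In particular, it is definable in $N$ if the extender of $L$ belongs to $N$.

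Indeed, if $\varphi=\bigcup_{\iota<\theta}\varphi_\iota$, then $L(\varphi)(b)=L(\varphi_\iota)(b)$ for some $\iota$.

**(N3)** Let $L$ be $\nu$-narrow on $V$, and let $G$ be generic for a $\nu^+$-closed forcing. Then $L''G$ generates a generic filter, so $L$ extends elementarily to $V[G]$. For a set $B\subseteq V$ in $V[G]$,

$$L(B)=\bigcup\{L(x):x\in V,\ x\subseteq B,\ |x|\le\nu\}.\tag{2.1}$$

## 3. The iterations

Write $\kappa\to\Theta$ if there is $i:V\to N$ with critical point $\kappa$, $i(\kappa)=\Theta$ and $V_\Theta\subseteq N$. We need a set $I$ of inaccessible cardinals above $\theta$, of order type $\theta^+$, such that $\kappa\to\Theta$ whenever $\kappa<\Theta$ are in $I$.

A 1-extendible $\kappa>\theta$ provides such a set. Let $V_{\kappa+1}\to V_{\kappa'+1}$ be a witnessing embedding, with derived normal measure $U$. Then $\kappa\to\kappa'$, as witnessed in $V_{\kappa'+1}$, so $\{\alpha:\alpha\to\kappa\}\in U$. For each $\alpha$ in this set, $\{\beta:\alpha\to\beta\}\in U$. Take a diagonal intersection. A supercompact cardinal is a limit of 1-extendible cardinals. See [K, §§23, 26].

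We treat two *schedules* at once. Each consists of a length $\zeta$, a function $\ell:\zeta\to\theta$ assigning a *level* to each step, and a regular cardinal $\sigma$.

- **Schedule I.** $\zeta=\sigma=\theta$, and $\ell$ takes each value cofinally often.
- **Schedule II.** $\zeta=\theta\cdot\omega$, $\sigma=\theta^+$, and $\ell(\theta\cdot n+\beta)=\beta$.

Put $\eta_t=\sup_{s\le t}(\ell(s)+1)$. For $t<\zeta$, both $t$ and $\eta_t$ are less than $\sigma$.

Choose from $I$ an increasing sequence $\langle\kappa_\alpha:\alpha<\theta\rangle$ and, above it, an increasing sequence $\langle\Theta_t:t\le\zeta\rangle$. Put
$$\nu_0=\theta,\qquad \nu_\alpha=\sup_{\beta<\alpha}\kappa_\beta\quad(0<\alpha\le\theta).$$
Thus $\nu_\alpha<\kappa_\alpha=\nu_{\alpha+1}$.

For $t<\zeta$ fix a $\kappa_{\ell(t)}$-narrow embedding $i_t:V\to N_t$ witnessing $\kappa_{\ell(t)}\to\Theta_t$. Since $\Theta_t$ is inaccessible, $N_t$ is closed under $\kappa_{\ell(t)}$-sequences.

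For $\alpha\le\theta$, the *$\alpha$-iteration* $\langle M^\alpha_t,j^\alpha_{s,t}:s\le t\le\zeta\rangle$ starts with $V$ and takes direct limits at limit stages. Writing $j^\alpha_t=j^\alpha_{0,t}$, its successor steps are

$$j^\alpha_{t,t+1}=\begin{cases}j^\alpha_t(i_t)&\text{if }\ell(t)\ge\alpha,\\ \mathrm{id}&\text{otherwise.}\end{cases}$$

Here $j^\alpha_t(i_t)$ is the ultrapower of $M^\alpha_t$ by the image of the extender of $i_t$. These are linear iterations by internal countably complete extenders, so all the models are well-founded.

The first $t$ extenders lie in $V_{\Theta_t}$. Hence, for $u\le v\le t$, the map $j^\alpha_{u,v}$ fixes $\Theta_t$. If $\ell(t)\ge\alpha$, then
$$j^\alpha_{t+1}=j^\alpha_t\circ i_t,\qquad M^\alpha_{t+1}=j^\alpha_t(N_t),\qquad j^\alpha_{t+1}(\kappa_{\ell(t)})=\Theta_t.$$
In this case $j^\alpha_{t,t+1}$ is discontinuous only at ordinals of $M^\alpha_t$-cofinality $j^\alpha_t(\kappa_{\ell(t)})$.

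For $\alpha\le\beta\le\theta$ define an embedding of $V$ by
$$L^{\alpha,\beta}_t=(j^\alpha_t)^{[\nu_\beta]}.$$
The next lemma says that it carries out all the steps whose levels lie in $[\alpha,\beta)$.

**Lemma 3.1.** *Write $L_t=L_t^{\alpha,\beta}$ and $\nu=\nu_\beta$.*

(a) *Every function $\nu\to M^\beta_t$ in $V$ is a union of at most $\theta$ elements of $M^\beta_t$.*

(b) *$L_t$ restricts to a $\nu$-narrow embedding $M^\beta_t\to M^\alpha_t$, and $L_t\circ j^\beta_{s,t}=j^\alpha_{s,t}\circ L_s$ on $M^\beta_s$. In particular, $j^\alpha_t=L_t\circ j^\beta_t$.*

(c) *If $\ell(t)\ge\beta$, then $L_{t+1}=L_t$.*

*Proof.* (a) Use induction on $t$. At successors, $M^\beta_{t+1}$ is closed under $\nu$-sequences in $M^\beta_t$. At limits, split the function according to the stage from which each value comes. Then use that $j^\beta_{s,t}(\psi)=j^\beta_{s,t}\circ\psi$ when $\mathrm{dom}(\psi)\subseteq\nu$.

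(b) We define $\nu$-narrow maps $h_t:M^\beta_t\to M^\alpha_t$ commuting with the iterations. Start with $h_0=\mathrm{id}$ and take direct limits at limit stages.

If $\ell(t)<\beta$, let $h_{t+1}=j^\alpha_{t,t+1}\circ h_t$. This is $\nu$-narrow by (N1).

If $\ell(t)\ge\beta$, then $h_t$ sends the extender used in the $\beta$-iteration to the one used in the $\alpha$-iteration. So $h_{t+1}=h_t\restriction M^\beta_{t+1}$ commutes as required. It is $\nu$-narrow because $M^\beta_{t+1}$ is closed under $\nu$-sequences in $M^\beta_t$.

By (a) and (N2), $L_t\restriction M^\beta_t$ is also $\nu$-narrow. It has the same extender as $h_t$, so the two maps are equal.

(c) The critical point of $j^\alpha_{t,t+1}$ exceeds $j^\alpha_t(\nu)$. ∎

In particular, $j^\alpha_t=L^{\alpha,\beta}_t$ whenever all steps before $t$ have level below $\beta$. So every $j^\alpha_t$ is $\nu_\theta$-narrow.

We next show that any one step can be performed first, with the rest of the iteration internal to its ultrapower.

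**Lemma 3.2.** *Let $s<\zeta$, $\beta=\ell(s)$, $\kappa=\kappa_\beta$ and $j=j^{\beta+1}_s$. Put*
$$k_s=(j\restriction N_s)^{[\nu_\theta]},\qquad e_s=k_s\circ i_s.$$

(a) *$k_s$ is definable in $N_s$ and agrees with $j$ on $V_{\Theta_s}$. The embedding $e_s$ is $\kappa$-narrow, and $e_s\restriction M_s^{\beta+1}=j(i_s)$.*

(b) *Let $\alpha\le\beta$. The $\alpha$-iteration from stage $s+1$ onward is definable in $N_s$. For every $t>s$ we have $j^\alpha_t=k\circ i_s$ for an embedding $k$ definable in $N_s$.*

*Proof.* Write $i=i_s$.

(a) The extender of $j$, and all functions $\nu_\theta\to V_{\Theta_s}$, belong to $V_{\Theta_s}\subseteq N_s$. This gives the first assertion. By continuity, $k_s$ and $j$ also agree on $P(\Theta_s)\cap N_s$. So for $A\subseteq\kappa$,
$$e_s(A)=j(i(A))=j(i)(j(A))=j(i)(A).$$
By (N1), $e_s$ is $\kappa$-narrow. By Lemma 3.1(a) and (N2), so is its restriction to $M_s^{\beta+1}$. That restriction has the same extender as $j(i)$, and hence equals it.

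(b) Let $z=i(\varphi)(b)\in N_s$, where $b<\Theta_s$. The embedding $i(j)$ of $N_s$ fixes $b$. Using (a),
$$j(z)=j(i)(j(\varphi))(j(b))=k_s\big(i(j(\varphi))(b)\big)=k_s\big(i(j)(z)\big).$$
Thus $j\restriction N_s$ is definable in $N_s$.

The embedding $L_s^{\alpha,\beta+1}$ is $\kappa$-narrow, with extender in $V_{\Theta_s}$. By (N2), its restriction to $N_s$ is definable in $N_s$. Therefore $j^\alpha_s\restriction N_s$ is definable in $N_s$, and so is $M^\alpha_{s+1}=j^\alpha_s(N_s)$.

The rest of the iteration is definable in $M^\alpha_{s+1}$. Take $k=j^\alpha_{s+1,t}\circ j^\alpha_s\restriction N_s$. ∎

**Lemma 3.3.** *Let $L=L^{\alpha,\beta}_t$ and $\nu=\nu_\beta$.*

(a) *If $s<t$ and $\alpha\le\ell(s)<\beta$, then $L=K\circ i_s$, where $K$ is $i_s(\nu)$-narrow and definable in $N_s$.*

(b) *Suppose $s<t$ and $\ell(s)\ge\beta$, or $s=t$ and $\beta=\ell(t)+1$. Then $N_s$ is closed under $\nu$-sequences and $L\restriction N_s$ is definable in $N_s$.*

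*Proof.* When $s<t$, write $j^\alpha_t=k\circ i_s$ as in Lemma 3.2.

For (a), take $K=k^{[i_s(\nu)]}$. Then $K\circ i_s$ is $\nu$-narrow and has the same extender as $L$.

For (b), by (N2) it suffices to see that the extender of $L$ belongs to $N_s$. If $s<t$, it is $k\restriction P(\nu)$. If $s=t$, it lies in $V_{\Theta_t}$. ∎

## 4. The models $O_s$

### Terms

A *term* is a finite expression built from constants, a binary symbol for function application, and unary symbols $\pi_s$ for $s<\zeta$. Constants are arbitrary sets. Given functions interpreting the unary symbols, a term has a value, where undefined applications give $0$. Our embeddings move a term by moving its constants.

An *$(\alpha,t)$-interpretation* is a sequence of functions $p_s$, for $s<t$ with $\ell(s)\ge\alpha$, such that

$$p_s(j^\alpha_{s,t}(\xi))=j^\alpha_{s+1,t}(\xi)\qquad(\xi<\Theta_s).\tag{4.1}$$

The functions need not belong to $V$.

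**Lemma 4.1.** *For every $\xi<\Theta_t$ there is a term $\tau\in V_{\Theta_t}$ such that $j^\alpha_t(\tau)$ has value $\xi$ under every $(\alpha,t)$-interpretation.*

*Proof.* Omit the superscript $\alpha$. By induction on $s\le t$, we construct in $V$ such a term for each $j_{s,t}(x)$ with $x\in V_{\Theta_t}\cap M_s$.

For $s=0$ use a constant. Limit stages and skipped steps are immediate. Otherwise write $x\in V_{\Theta_t}\cap M_{s+1}$ as $j_{s,s+1}(\varphi)(b)$, with $\varphi\in V_{\Theta_t}\cap M_s$ and $b<\Theta_s$. Then
$$j_{s+1,t}(x)=j_{s,t}(\varphi)\big(p_s(j_{s,t}(b))\big),$$
and the induction hypothesis applies to $\varphi$ and $b$. ∎

For $s<\zeta$ and $\xi<\Theta_s$, fix in $V$ such a term $\tau^s_\xi$ for the pair $(\alpha,t)=(\ell(s)+1,s)$.

### The forcing

Let $\mathbb H$ be the full support product of the following forcings, for $\alpha<\theta$ and $t<\zeta$. We use the same symbol for a coordinate and its generic object.

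| Coordinate | Forcing |
|---|---|
| $c_\alpha$ | $\mathrm{Col}(\nu_\alpha^+,<\kappa_\alpha)$ |
| $d_t$ | $\mathrm{Col}(\nu_{\eta_t}^+,<\Theta_t)$ |
| $g_t$ | partial functions $\Theta_t\to V_{\kappa_{\ell(t)}}$ of size at most $\kappa_{\ell(t)}$ |

Let $H$ be $V$-generic for $\mathbb H$. It adds no $\theta$-sequences of ordinals.

A ternary relation $R$ on ordinals *kills* $\xi$ if $\{(x,y):(\xi,x,y)\in R\}$ is a function from a smaller ordinal onto $\xi$. We regard a generic for $\mathrm{Col}(\nu^+,<\Theta)$ as a relation killing every ordinal in $[\nu,\Theta)$ except $\nu$ and $\nu^+$. For the ordinals between $\nu$ and $\nu^+$ we use fixed surjections from $V$.

Define the following sets of coordinates:

$$\begin{aligned}
Y(\alpha,t)&=\{c_\beta:\beta\ge\alpha\}\cup\{d_u,g_u:u<t,\ \ell(u)\ge\alpha\},\\
\mathrm{High}(s)&=\{c_\beta:\beta>\ell(s)\}\cup\{d_u:\eta_u>\ell(s)\}\cup\{g_u:\ell(u)\ge\ell(s)\},\\
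\mathrm{Low}(s)&=Y(0,s)\cup\{d_s\}\cup\{g_u:\ell(u)<\ell(s)\}.
\end{aligned}$$

The product over $Y(\alpha,t)$ is $\nu_\alpha^+$-closed and belongs to $V_{\Theta_t}$. The product over $\mathrm{High}(s)$ is $\kappa_{\ell(s)}^+$-closed. The sets $\mathrm{High}(s)$ and $\mathrm{Low}(s)$ overlap. This is harmless, because the first will be moved by $i_s$ and the second will not.

For $q\in\mathbb H\restriction\mathrm{High}(s)$, obtain $q^*$ from $i_s(q)$ as follows: for each $\xi\in\mathrm{dom}\,q(g_s)$, change the value of the $g_s$-coordinate at $i_s(\xi)$ to $\tau^s_\xi$. By the closure of $N_s$, this is a condition in $i_s(\mathbb H\restriction\mathrm{High}(s))$. The map $q\mapsto q^*$ preserves the order.

Let $H_s^*$ be the filter generated by $\{q^*:q\in H\restriction\mathrm{High}(s)\}$. Define
$$O_s=N_s[H_s^*][H\restriction\mathrm{Low}(s)]\subseteq V[H].$$

**Lemma 4.2.** *$O_s$ is a generic extension of $N_s$ and is closed under $\theta$-sequences in $V[H]$. An ordinal has cofinality greater than $\Theta_s$ in $O_s$ if and only if it does in $N_s$.*

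*Proof.* Let $\kappa=\kappa_{\ell(s)}$. By narrowness and closure, every dense open subset of $i_s(\mathbb H\restriction\mathrm{High}(s))$ in $N_s$ contains $i_s(D)$ for some dense open $D\in V$. Call $q$ *robust* if every change of fewer than $\kappa$ values of $q(g_s)$ produces a member of $D$.

Robust conditions are dense. To handle one change, make it, extend into $D$, and undo it. A given domain admits at most $\kappa$ changes, so one extension handles all of them. Repeat this $\kappa$ times and take the union. Since $\kappa$ is regular, every change on the final domain has been handled.

If $q\in H\restriction\mathrm{High}(s)$ is robust, then $q^*\in i_s(D)$, because $q^*$ differs from $i_s(q)$ in at most $\kappa<i_s(\kappa)$ values. So $H_s^*$ is $N_s$-generic. Its forcing is $\Theta_s^+$-closed in $N_s$.

The forcing $\mathbb H\restriction\mathrm{Low}(s)$ belongs to $N_s$. There it is the product of a poset of size $\Theta_s$ and a poset of partial functions of size at most $\nu_{\ell(s)}$ with values in $V_{\nu_{\ell(s)}}$. The second factor is $\kappa$-c.c. by the $\Delta$-system lemma. So the product is $\Theta_s^+$-c.c. in $N_s$.

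By Easton's lemma it keeps this chain condition in $N_s[H_s^*]$, and all its maximal antichains there belong to $N_s$. Hence $H\restriction\mathrm{Low}(s)$ is generic over $N_s[H_s^*]$. The assertion about cofinalities follows.

Finally, $O_s$ satisfies ZFC and contains every $\theta$-sequence of ordinals of $V[H]$. So it is closed under $\theta$-sequences. ∎

### Good relations

A relation $B$ on ordinals is *$(\alpha,t)$-good* if:

- **(G1)** $B\in V[H\restriction Y(\alpha,t)]$ and $B$ is bounded in $\Theta_t$;
- **(G2)** $B\in O_s$ for every $s<t$ with $\ell(s)\ge\alpha$.

A relation satisfying (G1) has a name in $V_{\Theta_t}$. Therefore

$$\text{(G1) implies that }B\in O_s\text{ for every }s\ge t.\tag{4.2}$$

So an $(\alpha,t)$-good relation is $(\alpha,t')$-good for all $t'\ge t$. All the models involved are closed under $\theta$-sequences in $V[H]$. We may therefore form sequences and unions of at most $\theta$ good relations inside each of them.

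For $t<\zeta$ and $\beta=\ell(t)$, call a relation $B$ on ordinals *$t$-ready* if:

- $B\in V[H\restriction(Y(\beta+1,t)\cup\{d_t,g_t\})]$ and $B$ is bounded in $\Theta_{t+1}$;
- $B\in O_t$, and $B\in O_s$ for every $s<t$ with $\ell(s)>\beta$.

Every $(\beta+1,t)$-good relation is $t$-ready.

**Lemma 4.3.**

(a) *If $\alpha\le\beta$ and $B$ is $(\beta,t)$-good, then $L_t^{\alpha,\beta}(B)$ is $(\alpha,t)$-good.*

(b) *If $\alpha\le\ell(t)$ and $B$ is $t$-ready, then $L_t^{\alpha,\ell(t)+1}(B)$ is $(\alpha,t+1)$-good.*

(c) *$j_t^{\ell(t)+1}(d_t)$ is $t$-ready.*

*Proof.* In (c), note that $j_t^{\ell(t)+1}=L_t^{\ell(t)+1,\eta_t}$. So in each part we apply a $\nu$-narrow embedding $L$ to a relation $B\in V[H\restriction Y]$, where $\mathbb H\restriction Y$ is $\nu^+$-closed. By (2.1), $L(B)\in V[H\restriction Y]$. The bounds are preserved, since $L$ fixes $\Theta_{t'}$ for $t'\ge t$. It remains to check membership in the required models $O_s$.

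Suppose $s$ falls under Lemma 3.3(a), so that $L=K\circ i_s$. In each part we then have $Y\subseteq\mathrm{High}(s)\setminus\{g_s\}$. On these coordinates $H^*_s$ is the unaltered image of $H$, so $i_s(B)\in O_s$. Moreover,
$$L(B)=\bigcup\{K(y):y\in N_s,\ y\subseteq i_s(B),\ |y|^{N_s}\le i_s(\nu)\},$$
because narrowness of $i_s$ puts each such $y$ inside $i_s(x)$ for some $x$ as in (2.1). Hence $L(B)\in O_s$.

Suppose $s$ falls under Lemma 3.3(b). Then $B\in O_s$ by hypothesis, and (2.1) can be evaluated in $O_s$.

The only remaining case is $s=t$ in (c). Here $d_t\in O_t$, and the sets $x$ in (2.1) lie in $V_{\Theta_t}$. On $V_{\Theta_t}$ the embedding agrees with $k_t$, which is definable in $N_t$. ∎

## 5. Good interpretations

The following proposition will let us adjoin $\theta$-sequences without leaving any $O_s$.

**Proposition 5.1.** *For all $\alpha\le\theta$ and $t\le\zeta$ there is an $(\alpha,t)$-interpretation consisting of $(\alpha,t)$-good functions.*

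*Proof.* We use induction on $t$, together with the following statement for $t<\zeta$.

> $(\ast)_t$ For each $\alpha\le\ell(t)$ there is an $(\alpha,t+1)$-good function $F^\alpha_t:j^\alpha_{t,t+1}(\Theta_t)\to\Theta_t$ such that $F_t^\alpha(j^\alpha_{t,t+1}(\xi))=\xi$ for all $\xi<\Theta_t$.

**Step 1: the proposition at $t$ implies $(\ast)_t$.**

Write $\beta=\ell(t)$, $\kappa=\kappa_\beta$, $j=j_t^{\beta+1}$, $k=k_t$ and $e=e_t$. Fix a good $(\beta+1,t)$-interpretation. If $x$ is a term whose value is an ordinal below $\Theta_t$, let $\mathrm{val}(x)$ be that value. Otherwise let $\mathrm{val}(x)=0$.

Define $F:e(\Theta_t)\to\Theta_t$ by

$$F(x)=\begin{cases}\xi&\text{if }x=e(\xi),\\ \mathrm{val}(e(g_t)(x))&\text{if }x\notin e''\Theta_t.\end{cases}\tag{5.1}$$

Here $e(g_t)$ is given by (N3). We claim that $F$ is $t$-ready. The first requirement is clear.

Let $s<t$ with $\ell(s)>\beta$. By Lemma 3.2, the extender of $e$ belongs to $M_t^{\beta+1}\subseteq N_s$. By (N2), $e\restriction N_s$ is definable in $N_s$. Since $g_t$ is a coordinate in $\mathrm{Low}(s)$, formula (2.1) gives $e(g_t)\in O_s$. The interpretation also belongs to $O_s$. So (5.1) can be evaluated in $O_s$.

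For $O_t$ we need a different description of $F$. Let $g^*$ be the $g_t$-coordinate of $H_t^*$, and put
$$G=\bigcup\{k(y):y\in N_t,\ y\subseteq g^*,\ |y|^{N_t}\le\Theta_t\}\in O_t.$$
By narrowness of $i_t$, the sets $q^*(g_t)$ with $q\in H\restriction\mathrm{High}(t)$ are cofinal among these $y$.

The function $q^*(g_t)$ is obtained from $i_t(q(g_t))$ by at most $\kappa$ changes. Since $k$ fixes every ordinal up to and including $\kappa$, it moves this set of changes pointwise. Consequently $G$ agrees with $e(g_t)$ outside $e''\Theta_t$, while
$$G(e(\xi))=k(\tau^t_\xi)=j(\tau^t_\xi).$$
The last term has value $\xi$. Hence $F=\mathrm{val}\circ G$. The interpretation belongs to $O_t$ by (4.2), so $F\in O_t$. This proves the claim.

Let $F^\alpha_t=L_t^{\alpha,\beta+1}(F)$. It is $(\alpha,t+1)$-good by Lemma 4.3(b). The function $F$ is a left inverse of $e\restriction\Theta_t=j(i_t\restriction\Theta_t)$. By elementarity and Lemma 3.1, $F^\alpha_t$ is a left inverse of
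$$j^\alpha_t(i_t\restriction\Theta_t)=j^\alpha_{t,t+1}\restriction\Theta_t.$$

**Step 2: the statements $(\ast)_u$ for $u<t$ imply the proposition at $t$.**

Fix $s<t$ and put $\beta=\ell(s)$. We first construct a good left inverse of $j^\beta_{s,t}\restriction\Theta_s$.

For $s\le u\le t$ let $\gamma_u=j^\beta_{s,u}(\Theta_s)\le\Theta_u$. Define $r_{u,u+1}:\gamma_{u+1}\to\gamma_u$ as follows. If $\ell(u)<\beta$, it is the identity. Otherwise it is $F^\beta_u\restriction\gamma_{u+1}$, with values outside $\gamma_u$ replaced by $0$. These maps are $(\beta,t)$-good.

Extend them to maps $r_{u,v}:\gamma_v\to\gamma_u$, for $s\le u\le v\le t$, by
$$r_{u,u}=\mathrm{id},\qquad r_{u,v+1}=r_{u,v}\circ r_{v,v+1},$$
and, for limit $v>u$, by
$$r_{u,v}(j^\beta_{w,v}(x))=r_{u,w}(x)\qquad(u\le w<v,\ x<\gamma_w).$$
Induction on $v$ shows that this is well defined and that, for $u\le w\le v$,
$$r_{u,v}\circ j^\beta_{w,v}\restriction\gamma_w=r_{u,w},\qquad r_{u,v}=r_{u,w}\circ r_{w,v}.$$
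In particular, $r_{s,t}$ is a left inverse of $j^\beta_{s,t}\restriction\Theta_s$. For $u<v$, the map $r_{u,v}$ satisfies (G1) for $(\beta,v)$.

To check (G2) for $r_{s,t}$, let $h<t$ with $\ell(h)\ge\beta$. If $u>h$, then $r_{u,t}\in O_h$: the one-step maps belong to $O_h$, and the iteration from stage $u$ onward is definable in $N_h$. This settles the case $h<s$. If $h\ge s$, then
$$r_{s,t}=r_{s,h}\circ r_{h,h+1}\circ r_{h+1,t}.$$
The first factor is the identity or belongs to $O_h$ by (4.2). We have just seen that the other two belong to $O_h$. Thus $r_{s,t}$ is $(\beta,t)$-good.

Now let $\alpha\le\beta$, write $L_u=L_u^{\alpha,\beta}$, and put $p_s=L_t(r_{s,t})$. This is $(\alpha,t)$-good by Lemma 4.3(a). We verify (4.1).

By Lemma 3.1, any $\xi<\Theta_s$ equals $L_s(\varphi)(b)$ for some $\varphi:\nu_\beta\to\Theta_s$ in $M_s^\beta$ and some $b<L_s(\nu_\beta)$. The function $\varphi$ belongs to $M^\beta_{s+1}$ and is fixed by $j^\beta_{s+1,t}$, which fixes every ordinal below $\Theta_s$. Also $L_{s+1}=L_s$, and $j^\alpha_{s,s+1}$ fixes $b$.

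With $b'=j^\alpha_{s,t}(b)$, Lemma 3.1 now gives
$$j^\alpha_{s,t}(\xi)=L_t(j^\beta_{s,t}\circ\varphi)(b'),\qquad j^\alpha_{s+1,t}(\xi)=L_t(\varphi)(b').$$
Applying $L_t$ to the identity $r_{s,t}\circ j^\beta_{s,t}\circ\varphi=\varphi$ yields (4.1). ∎

## 6. Good collapses

A relation *thins* an interval if it kills all but fewer than $\sigma$ of its elements. Relations thinning fewer than $\sigma$ disjoint intervals can be combined: restrict each to its interval and take the union.

If $R$ thins $[a,b)$ and $L$ is lifted as in (N3), then $L(R)$ thins $[L(a),L(b))$. Indeed, the exceptional set has size at most $\theta$, so $L$ moves it pointwise.

**Proposition 6.1.** *For all $t<\zeta$ and $\beta<\theta$, some $(\beta,t)$-good relation $R^\beta_t$ thins $[\nu_\beta,j_t^\beta(\kappa_\beta))$.*

*Proof.* Use induction on $t$, for all $\beta$ at once. For $t=0$ take $c_\beta$.

The map $j^\beta_{s,t}$ fixes all ordinals below $j^\beta_s(\kappa_\beta)$. So for limit $t$,
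$$j^\beta_t(\kappa_\beta)=\sup_{s<t}j^\beta_s(\kappa_\beta),\tag{6.1}$$
and we combine the earlier relations.

In passing from $t$ to $t+1$, the interval changes only if $\ell(t)=\beta$. It then grows by $[j^\beta_t(\kappa_\beta),\Theta_t)$. Put $j=j_t^{\beta+1}$.

For $\beta<\gamma<\eta_t$, the relation $L_t^{\beta+1,\gamma}(R_t^\gamma)$ is $(\beta+1,t)$-good and thins $[j(\nu_\gamma),j(\kappa_\gamma))$. These fewer than $\sigma$ intervals partition $[\kappa_\beta,j(\nu_{\eta_t}))$. The relation $j(d_t)$ is $t$-ready and thins $[j(\nu_{\eta_t}),\Theta_t)$.

Combining them gives a $t$-ready relation $B$ that thins $[\kappa_\beta,\Theta_t)$. By Lemma 4.3(b), $L_t^{\beta,\beta+1}(B)$ is $(\beta,t+1)$-good. It thins $[j^\beta_t(\kappa_\beta),\Theta_t)$. Combine it with $R^\beta_t$. ∎

## 7. The model

From now on write
$$j=j^0_\zeta,\quad M=M^0_\zeta,\quad L^\beta=L^{0,\beta}_\zeta,\quad \mu_\beta=j(\kappa_\beta),\quad \bar\mu_\beta=j(\nu_\beta).$$
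Thus $\bar\mu_0=\theta$, and $\bar\mu_\beta=\sup_{\alpha<\beta}\mu_\alpha$ for $\beta>0$. Equation (6.1) also holds at $t=\zeta$. Hence
$$\mu_\beta=\sup_{t<\zeta}L^\beta(j_t^\beta(\kappa_\beta)),$$
and $\mu_\beta$ has cofinality $\mathrm{cf}(\zeta)\le\theta$ in $V$.

Let $X$ be a set of ordinals coding, in an absolute way:

- a set of ordinals in $M$ that codes $V_{\Theta_\zeta}\cap M$;
- a good $(0,\zeta)$-interpretation;
- the relations $L^\beta(R^\beta_t)$ for $\beta<\theta$ and $t<\zeta$, which are $(0,\zeta)$-good by Lemma 4.3(a).

Let $W=\mathbf L[X]$, the universe constructible from $X$. It is a model of ZFC with the following properties.

**(W1)** $W\subseteq O_s$ for every $s<\zeta$.

Indeed, $M\subseteq N_s$ by Lemma 3.2, and the other ingredients of $X$ are good.

**(W2)** $W$ contains every $\theta$-sequence of ordinals below $\Theta_\zeta$ from $V[H]$.

Such a sequence belongs to $V$. Choose terms $\tau_\iota$ for its entries by Lemma 4.1. Then
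$$\langle j(\tau_\iota):\iota<\theta\rangle=j(\langle\tau_\iota:\iota<\theta\rangle)\in V_{\Theta_\zeta}\cap M,$$
and $W$ can evaluate these terms. In particular, $W$ and $V$ have the same subsets of $\theta$.

**(W3)** If $\xi<\mu_\beta$, then $[\bar\mu_\beta,\xi]$ contains fewer than $\sigma$ cardinals of $W$.

This follows from Proposition 6.1.

### Cofinalities in $W$

Call an ordinal, or a linear order belonging to $W$, *$s$-large* if its cofinality in $O_s$ exceeds $\Theta_s$. By (W1), this depends only on its cofinality in $W$. For ordinals it can be tested in $N_s$, by Lemma 4.2.

**Lemma 7.1.** *If $\delta<\mu_\beta$, then for all sufficiently large $s$ with $\ell(s)\ge\beta$, the ordinal $\delta$ is not $s$-large.*

*Proof.* We may assume that $\delta$ is a limit ordinal. For all large $s$ write $\delta=j^0_{s,\zeta}(\delta_s)$. If $\ell(s)\ge\beta$, then $\delta_s$ is below the critical point of step $s$. So $\delta_{s+1}=\delta_s<\Theta_s$.

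The map $j^0_{s+1,\zeta}$ is definable in $N_s$. If it is continuous at $\delta_{s+1}$, then $\mathrm{cf}^{N_s}(\delta)<\Theta_s$.

Otherwise some step $u>s$ is discontinuous at $\delta_u$. Then $\delta_u$ has $M^0_u$-cofinality $j^0_u(\kappa_{\ell(u)})$, so $\mathrm{cf}^M(\delta)=\mu_{\ell(u)}$. Thus $\delta$ has cofinality at most $\theta$ in $V$, and hence in $N_s$. ∎

Let $\Lambda=\nu_\theta^+$. For $t<\zeta$ and $\beta=\ell(t)$, put
$$\varepsilon_t=L^\beta(j^\beta_t(\Lambda)),\qquad\rho_t=\mathrm{cf}^W(\varepsilon_t).$$

**Lemma 7.2.**

(a) *If $s<t$ or $\ell(s)<\ell(t)$, then $\mathrm{cf}^{N_s}(\varepsilon_t)=i_s(\Lambda)$, and so $\rho_t$ is $s$-large.*

(b) *$\rho_t>\theta$ and $\bar\mu_{\ell(t)}\le\rho_t<\mu_{\ell(t)}$.*

(c) *Let $U\in W$ be an ultrafilter on a set $T\subseteq\zeta$, with $\{t\in T:t>s\}\in U$. Then $\mathrm{cf}^W(\prod_{t\in T}\rho_t/U)$ is $s$-large.*

*Proof.* Put $\beta=\ell(t)$ and $\xi=j^\beta_t(\Lambda)$. By narrowness, both $\xi$ and $\varepsilon_t$ have cofinality $\Lambda$ in $V$.

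(a) Suppose $\ell(s)<\beta$. Write $L^\beta=K\circ i_s$ as in Lemma 3.3(a). The ordinal $i_s(\xi)$ has $N_s$-cofinality $i_s(\Lambda)$. The map $K$ is definable in $N_s$ and is continuous at this ordinal.

Suppose instead that $s<t$ and $\ell(s)\ge\beta$. Write $j^\beta_t=k\circ i_s$ as in Lemma 3.2(b). Since $j^\beta_t$ is continuous at $\Lambda$, the map $k$ is continuous at $i_s(\Lambda)$. So $\mathrm{cf}^{N_s}(\xi)=i_s(\Lambda)$. Now $L^\beta$ is continuous at $\xi$, and $L^\beta\restriction N_s$ is definable in $N_s$ by Lemma 3.3(b).

(b) We have $\rho_t>\theta$ because $V[H]$ has no new $\theta$-sequences. Since $\xi<\Theta_t=j^\beta_{t+1}(\kappa_\beta)$, we have $\varepsilon_t<\mu_\beta$. For $\alpha<\beta$, the cardinal $\rho_t$ is $s$-large for every $s$ of level $\alpha$. So $\rho_t\ge\mu_\alpha$ by Lemma 7.1.

(c) We may discard the $t\le s$ and replace each $\rho_t$ by $\varepsilon_t$. By (W2), the product $\prod_t\varepsilon_t$ is the same in $W$, $N_s$ and $O_s$.

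Choose in $N_s$ increasing cofinal maps $f_t:i_s(\Lambda)\to\varepsilon_t$. The functions $t\mapsto f_t(x)$, for $x<i_s(\Lambda)$, are pointwise increasing and cofinal in the product. So in $O_s$ the ultraproduct has the same cofinality as $i_s(\Lambda)$, which is greater than $\Theta_s$. ∎

Fix $\beta<\theta$. By Lemmas 7.1 and 7.2(a), each value of $\rho_t$ occurs for only boundedly many $t$ of level $\beta$. We can therefore choose a set $T_\beta\subseteq\ell^{-1}\{\beta\}$, cofinal in $\zeta$ and of order type $\mathrm{cf}(\zeta)$, on which $\rho_t$ is strictly increasing. Put
$$A_\beta=\{\rho_t:t\in T_\beta\},\qquad\mu_\beta'=\sup A_\beta\in(\bar\mu_\beta,\mu_\beta].$$

By (W2), $A_\beta\in W$. In $W$, the cardinal $\mu_\beta'$ is singular of cofinality $\mathrm{cf}(\zeta)$, and $\bar\mu_\theta=\sup_\beta\mu'_\beta$ is singular of cofinality $\theta$.

Let $U\in W$ be an ultrafilter on $A_\beta$ containing the cobounded sets. By Lemma 7.2(c), $\mathrm{cf}^W(\prod A_\beta/U)$ is $s$-large for every $s$. By Lemma 7.1 it is not below $\bar\mu_\theta$. Since it is regular in $W$,

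$$\mathrm{cf}^W\Big(\prod A_\beta/U\Big)>\bar\mu_\theta.\tag{7.1}$$

### Proof of Theorem 1.2

Use Schedule II. By (W3), $W$ has at most $\theta$ cardinals below $\bar\mu_\theta$. So $\bar\mu_\theta=\aleph_\delta^W$ for some $\delta<\theta^+$. The cardinals $\mu'_\beta$, for $\beta<\theta$, are distinct and have cofinality $\omega$. By (7.1), $\mathrm{pp}(\mu'_\beta)>\aleph_\delta$ in $W$. ∎

### Proof of Theorem 1.1

Use Schedule I. The interval $[\bar\mu_\beta,\mu_\beta)$ contains the $\theta$ many $W$-cardinals of $A_\beta$. By (W3), each of its proper initial segments contains fewer than $\theta$ cardinals of $W$. So the $W$-cardinals in this interval have order type $\theta$, and $\mu'_\beta=\mu_\beta$.

Since $\theta$ is a successor cardinal, there are fewer than $\theta$ cardinals below it. Hence in $W$,
$$\mu_\beta=\aleph_{\theta\cdot(\beta+1)}\quad(\beta<\theta),\qquad\bar\mu_\gamma=\aleph_{\theta\cdot\gamma}\quad(0<\gamma\le\theta).$$

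**Claim.** *$(\mu_\gamma^+)^W$ is $s$-large whenever $\ell(s)=\gamma$.*

The embedding $j$ is continuous at $\kappa_\gamma^+$. By Lemma 3.2(b), $j(\kappa_\gamma^+)$ therefore has $N_s$-cofinality $i_s(\kappa_\gamma^+)>\Theta_s$, for every $s$ of level $\gamma$. By Lemma 7.1, its $W$-cofinality is at least $\mu_\gamma$, and so exceeds the singular cardinal $\mu_\gamma$. But $j(\kappa_\gamma^+)=(\mu_\gamma^+)^M\le(\mu_\gamma^+)^W$. Thus equality holds, and the claim follows.

**$\mu_0$ is a strong limit in $W$.** Let $\theta\le\xi<\mu_0=\sup_{t<\zeta}\Theta_t$. Choose $s$ of level $0$ with $\Theta_s>\xi$. Then $\mathbb H\restriction\mathrm{Low}(s)$ is the product of a poset of size less than $\Theta_s$ and the Levy collapse adding $d_s$. It is $\Theta_s$-c.c. and has size $\Theta_s$.

So $O_s$ has at most $\Theta_s$ subsets of $\xi$. By the claim, $2^{|\xi|}\le\mu_0$ in $W$. Equality is impossible by König's theorem, since $\mathrm{cf}(\mu_0)=\theta$.

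**For limit $\gamma<\theta$, $\mathrm{pp}(\bar\mu_\gamma)=\mu_\gamma$ in $W$.** For the lower bound, let $\bar\mu_\gamma\le\xi<\mu_\gamma$. By (W3) and Lemma 7.1, there is an $s$ such that no $W$-cardinal in $[\bar\mu_\gamma,\xi]$ is $s$-large.

For $\beta$ in a cofinal subset of $\gamma$ of order type $\mathrm{cf}(\gamma)$, choose $t_\beta>s$ of level $\beta$. The cardinals $\rho_{t_\beta}$ are increasing and cofinal in $\bar\mu_\gamma$. Any cardinal they represent at $\bar\mu_\gamma$ exceeds $\bar\mu_\gamma$ and is $s$-large by Lemma 7.2(c). It therefore exceeds $\xi$.

For the upper bound, suppose $\mathrm{pp}(\bar\mu_\gamma)>\mu_\gamma$. By (P1), $\mu_\gamma^+=\mathrm{cf}(\prod A/U)$ in $W$ for some $A\subseteq\bar\mu_\gamma$ of size less than $\theta$. By Lemma 7.1, choose $s$ of level $\gamma$ such that no member of $A$ is $s$-large. Then in $N_s$ the product $\prod A$ has a cofinal subset of size at most $\Theta_s^\theta=\Theta_s$. This contradicts the claim.

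**The final model.** Let $\lambda=(\bar\mu_\theta^+)^W$, and force over $W$ with $\mathrm{Col}(\lambda,2^{\bar\mu_\theta})$. This adds no sequences of length $\bar\mu_\theta$. It preserves the cardinals up to $\lambda$ and the two properties just proved, and it makes $2^{\bar\mu_\theta}=\lambda$.

By (7.1) and (P2), each $\prod A_\beta$ is $\lambda$-directed modulo the bounded ideal in $W$, and it remains so in the extension. There it has size at most $\lambda$, so its true cofinality is $\lambda$. Thus $\mathrm{pp}(\mu_\beta)=2^{\mu_\beta}=\lambda$ for every $\beta<\theta$. ∎
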